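\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hd}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\pf}{\par\smallskip\noindent\textit{Proof.}\ }
\newcommand{\eop}{\hfill$\square$\par}
\title{The Auslander conjecture for dimension less than 8}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract.} Auslander's conjecture asserts that a group of affine
transformations acting properly discontinuously and cocompactly on $\R^n$ is
virtually solvable. Abels, Margulis and Soifer proved it for $n\le 6$. We prove it
for $n\le 7$. In particular, the linear part of such a group cannot be Zariski dense
in $SO(4,3)$ or in $G_2$, which answers two questions of theirs. The proof combines
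the Margulis sign with estimates of asymptotic dimension.

\section{Introduction}

Let $\Aff(\R^n)$ be the affine group and let $l(g)$ denote the linear part of
$g\in\Aff(\R^n)$. A subgroup $\G$ is \emph{crystallographic} if it acts on $\R^n$
properly discontinuously with compact quotient. The torsion free ones are the
fundamental groups of compact complete affinely flat manifolds. By Bieberbach's
theorem, a crystallographic group of Euclidean isometries is virtually abelian. The
expected affine analogue goes back to [Au].

\hd{The Auslander Conjecture.} \emph{A crystallographic subgroup of $\Aff(\R^n)$ has a
solvable subgroup of finite index.}
\medskip

Milnor [Mi] asked whether compactness of the quotient is needed. It is: Margulis [M1]
constructed free groups acting properly discontinuously on $\R^3$. Abels, Margulis
and Soifer [AMS1] constructed such groups with linear part Zariski dense in
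$SO(k+1,k)$, for every odd $k$.

Fried and Goldman [FG] proved the conjecture for $n\le3$. It holds if $l(\G)$
preserves a quadratic form of signature $(p,1)$ [GK] or $(p,2)$ [AMS2]. It also holds
if all simple factors of the Zariski closure have real rank at most one [GrM], [S],
[To1]. Tomanov [To2] proved it for $n\le5$, and Abels, Margulis and Soifer [AMS3] for
$n\le6$. To our knowledge this is the best bound so far; see [DDGS] for a survey.

The paper [AMS3] ends with two problems: can the linear part of a crystallographic
group on $\R^7$ be Zariski dense in $SO(4,3)$, or in the split group
$G_2\subset SO(4,3)$? The case of Anosov linear parts is treated in [C], but nothing
forces a linear part to be Anosov. We prove the following.

\hd{Main Theorem.} \emph{Every crystallographic subgroup of $\Aff(\R^n)$, $n\le7$, is
virtually solvable.}

\hd{Theorem B.} \emph{Let $\G\subset\Aff(\R^7)$ be finitely generated and act properly
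discontinuously. If $l(\G)$ is Zariski dense in $SO(4,3)$ or in $G_2$, then $\G$ has
asymptotic dimension at most $6$. Hence $\G$ is not crystallographic.}
\medskip

The idea is this. Properness forces all Margulis invariants to have one sign. In the
limit this becomes an inequality between two bilinear forms on spinors. A group of
large asymptotic dimension contains elements which imitate the elements of a small
solvable subgroup. For these elements the two forms have special symmetry, and the
symmetry is incompatible with the inequality.

Several ingredients are not new. The reduction in section 3 is the cohomological
argument of [FG], [S], [To1], [To2]. Lemma 2.3 extends the opposite sign lemma of
[M1], [AMS1] and Proposition 2.9 of [AMS3], and 4.3 is close in spirit to [AMS1],
[AMS2]. Viewing the Margulis invariant as the derivative of an eigenvalue goes back to
[GM]; see also [DZ]. The link between signs and invariant cones used in section 5
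comes from [Be2].

Section 2 collects the tools. In section 3 we reduce the Main Theorem to six cases.
Four of them are excluded in section 4 by dynamical arguments. Section 5 treats
$SO(3,3)$. Section 6 contains the proofs of Theorem B and of the Main Theorem. We do
not settle the conjecture for $n\ge8$; section 7 says where the method stops.

\section{Dynamical and dimensional preliminaries}

\hd{2.1. Notation and terminology.} ``Proper'' means properly discontinuous.
\emph{Generic} means outside a suitable proper Zariski closed subset. If $g$ acts
linearly on $T$, then $T^+(g)$, $T^0(g)$, $T^-(g)$ are the sums of its generalized
eigenspaces for the eigenvalues of modulus $>1$, $=1$, $<1$. Put
$T^{\ge}=T^+\oplus T^0$. We use two standard facts.
\begin{itemize}
\item[(Z)] The Zariski closure of $\{g^m:m\ge m_0\}$ is a group, so it contains $1$
and $g$.
\item[(B)] In a Zariski dense subgroup of a semisimple group, the $\R$-regular
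elements are Zariski dense. The closure of the union of the rays through the Jordan
projections is a convex cone with non-empty interior, invariant under the opposition
involution [Be1].
\end{itemize}
In a group with a unipotent radical, we call an element $\R$-regular if it is so
modulo the radical. Such elements are again Zariski dense, by (Z): if $g$ is one,
then so is $g^m\tau$ for generic $\tau$ and large $m$.

\hd{2.2. Triangular actions.} An action on $X=T_1\times\dots\times T_r$ is
\emph{triangular} if
\[(gx)_i=\rho_i(g)x_i+f_i(g;x_1,\dots,x_{i-1}),\]
with linear representations $\rho_i$ and polynomials $f_i$. An affine action is
triangular with $r=1$, and also with respect to any invariant flag. An element with
no eigenvalue $1$ on $\bigoplus T_i$ has a fixed point.

Call $g$ \emph{hyperbolic off} $T_j$ if $T_i^0(g)=0$ for $i\ne j$ and $\rho_j(g)$ is
semisimple on $T_j^0(g)$. Then $g$ has a unique fixed point in
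$T_1\times\dots\times T_{j-1}$, and it acts affinely on the fibre $T_j$ over that
point. Let $t_g\in\ker(\rho_j(g)-1)$ be its translation vector there. We have
$t_{g^{-1}}=-t_g$ and $t_{\tau g\tau^{-1}}=\rho_j(\tau)t_g$. If $t_g=0$, then $g$ has
a fixed point in $X$.

\hd{Lemma 2.3.} \emph{Let $g,h$ be hyperbolic off $T_j$, with $g$ of infinite order
and $T_i^+(g)\ne T_i^+(h)$ for some $i$. Suppose that
$T_i^{\ge}(g)+T_i^{\ge}(h)=T_i$ for all $i$, and that
$t_g-ct_h\in T_j^+(g)+T_j^+(h)$ for some $c>0$. Then $\langle g,h\rangle$ does not act
properly.}

\pf Along a backward orbit of $g$ the $i$-th coordinate satisfies
$e_{k+1}=\rho_i(g)^{-1}e_k+w_k$, where $w_k$ is a polynomial in the preceding
coordinates. The same holds for $h$. We choose the coordinates of a point $x_n$ in
order. Put $m=\lfloor cn\rfloor$.

Let $i<j$. If $w_k$ converges exponentially, then so does $e_k$, for all $e_0$ in one
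coset of $T_i^+(g)$. This coset meets the corresponding coset for $h$. So we get a
point of $T_1\times\dots\times T_{j-1}$ whose two backward orbits converge
exponentially.

For $i=j$, the sequence $e_k+kt_g$ is bounded for all $e_0$ in one coset of
$T_j^{\ge}(g)$, and similarly for $h$. Take $e$ in both cosets, and take
$u\in(t_g+T_j^+(g))\cap(ct_h+T_j^+(h))$. Start at $e+nu$. Then
$e_k=O(1+n-k)$ for $g$ and $k\le n$, and $e_k=O(1+m-k)$ for $h$ and $k\le m$.

Let $i>j$, and suppose that $|w_k|$ is bounded by a polynomial in $n-k$. Require the
$T_i^-(g)$-component of $e_n$ to vanish. This confines $e_0$ to a coset of $T_i^+(g)$
at polynomial distance from $0$. That coset meets the corresponding one for $h$ in a
point of polynomial size. Summing geometric series, we see that $|e_k|$ is then
bounded by a polynomial in $n-k$, and similarly for $h$.

Thus $g^{-n}x_n$ and $h^{-m}x_n$ are bounded. The elements $h^{-m}g^n$ are pairwise
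distinct, because no positive power of $g$ is a non-negative power of $h$. \eop

\hd{2.4. Asymptotic dimension.} A metric space has $\asdim\le m$ if for every $r$ it is
a union of $m+1$ sets whose $r$-connected components have bounded diameter. A family
has $\asdim\le m$ \emph{uniformly} if the bound depends only on $r$. Let $f:Y\to Z$ be
large scale uniform, that is, let $d(fy,fy')$ be bounded in terms of $d(y,y')$. Write
$\asdim f\le m$ if, for each $R$, the subsets of $Y$ whose image has diameter $\le R$
have $\asdim\le m$ uniformly. We use the following results.
\begin{itemize}
\item[(D1)] A group acting properly and cocompactly on $\R^n$ has $\asdim\ge n$ [Dr].
\item[(D2)] $\asdim Y\le\asdim f+\asdim Z$ [BD], [BDLM].
\item[(D3)] A finite union of sets with $\asdim\le m$ has $\asdim\le m$ [BDLM].
\end{itemize}
The bounds obtained in (D2) and (D3) depend only on the bounds assumed, so both
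statements apply to families. Groups carry left invariant metrics.

Let $S=BK$, $B=AN$, be an Iwasawa decomposition of a connected semisimple linear Lie
group, and let $J$ be a closed connected normal subgroup of $B$. By (D2),
$\asdim B/J\le\dim B/J$. Let $\G$ be finitely generated and let $l:\G\to S$ be a
homomorphism. Write $l(\g)=p_\g k_\g$ with $p_\g\in B$, $k_\g\in K$. The map
$f_J:\G\to B/J$, $\g\mapsto p_\g J$, is large scale uniform. If $f_J(Y)$ has diameter
$\le R$, then there is $p\in B$ such that
\[ l(\g)=p\,j_\g c_\g,\qquad j_\g\in J,\quad c_\g\in C_R\qquad(\g\in Y), \tag{2.1}\]
where $C_R\subset S$ is a compact set depending only on $R$.

\hd{Lemma 2.5.} \emph{If $\asdim\G>\dim B/J$, then there are $\g_n\to\infty$ in $\G$
with $l(\g_n)=c_n^{-1}j_nc_n'$, where $j_n\in J$ and the sequences $c_n,c_n'$ converge
to the same element of $S$.}

\pf By (D2), $\asdim f_J>0$. So for some $R$ there are arbitrarily large sets $Y$ as
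in (2.1). A sufficiently large one contains $\g,\g'$ at distance $\ge n$ with
$c_\g,c_{\g'}$ at distance $\le1/n$. Put $\g_n=\g^{-1}\g'$ and pass to a subsequence.
\eop

\section{Possible linear parts}

Taking the product with a lattice of translations, we may assume that $n=7$. Until
the end of section 5, $\G$ is a crystallographic group on $V=\R^7$ which is not
virtually solvable, and $G$ is its Zariski closure. Passing to finite index, we assume
that $\G$ is torsion free, that $G$ is Zariski connected, and that $\G$ lies in the
Euclidean identity component of $G$.

\hd{Proposition 3.1.} \emph{After passing to finite index, there are a quotient
$\bar G$ of $G$ and a triangular action of $\bar G$ on $X=T_1\times\dots\times T_r$,
with irreducible $T_i$, such that the image $\bar\G$ of $\G$ acts freely, properly and
cocompactly. Let $d=\dim X$ and $T=\bigoplus T_i$. Let $S$ be a semisimple part of
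$\bar G$ and $X_S$ its symmetric space. Then:}
\begin{enumerate}
\item[(1)] \emph{$\bar\G$ has no non-trivial solvable normal subgroup, and it projects
isomorphically onto a discrete subgroup of $\bar G/\mathrm{Rad}\,\bar G$;}
\item[(2)] \emph{$S$ acts faithfully on $T$, the module $T$ is a quotient of $V$ under
the semisimple part of $G$, and $X=V$ if $d=7$;}
\item[(3)] \emph{every element of $\bar G$ has the eigenvalue $1$ on $T$;}
\item[(4)] \emph{$S$ has a simple factor of real rank $\ge2$, and $d<\dim X_S$.}
\end{enumerate}

\pf Write $G=H\ltimes U$, with $U$ unipotent and $H$ reductive and fixing $0$. The
orbit $U0=G0$ is closed, contractible and $\G$-invariant. Since $\G$ has cohomological
dimension $7$, it equals $V$.

The group $\Delta=\G\cap\mathrm{Rad}\,G$ is polycyclic. Its Zariski closure is normal in
$G$ and has the same orbits as its unipotent radical $N$. We have
$\dim N\le\operatorname{rank}\Delta$ [R, Lemma 4.36], and $\Delta$ acts properly on each
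$N$-orbit. So $N$ acts freely, and $\Delta$ is cocompact on each orbit. Put
$X=N\backslash V$. The submersion $\Delta\backslash V\to X$ has compact connected
fibres, so it is proper. Hence $\bar\G=\G/\Delta$ acts properly and cocompactly on $X$.
By Selberg's lemma we may assume that $\bar\G$ is torsion free. Let $\bar G$ be the
group induced by $G$ on $X$.

Join $N$ to $U$ by a series of normal subgroups of $G$ whose quotients are irreducible
and centralized by $U$. Each quotient acts freely or trivially on the corresponding
orbit space. So $X$ is a tower of principal bundles under vector groups, and the
action is triangular. As an $H$-module, $T$ is the tangent space of $X$ at the image
of $0$. This gives (2). Statement (3) holds on $\bar\G$ because the action is free, and
so it holds on $\bar G$.

The group $\bar\G$ is torsion free and Zariski dense in $G/\mathrm{Rad}\,G$, so it has no
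non-trivial solvable normal subgroup. By Auslander's theorem [R, 8.24], the closure of
its image in $\bar G/\mathrm{Rad}\,\bar G$ has solvable identity component. That component
is normal, hence trivial. This proves (1) and shows that $d\le\dim X_S$.

Tomanov [To2] proved that a group acting properly and cocompactly on a homogeneous
space of an algebraic group is virtually solvable, provided that the stabilizer
contains a maximal reductive subgroup and no simple factor has real rank $\ge2$. So $S$
has a factor of rank $\ge2$. If $d=\dim X_S$, then $\bar\G$ acts cocompactly on $X_S$,
and it contains an irreducible lattice of a semisimple group of rank $\ge2$. The
Zariski closure of this lattice in $\bar G$ is semisimple [M2, IX.6.15], so it fixes a
point of $X$. This is impossible. \eop

\hd{3.2. The list.} Among the irreducible summands of $T$ on which a factor of rank
$\ge2$ acts non-trivially, let $F$ have maximal dimension. The possibilities for the
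group induced on $F$ are as follows, with the dimension of its symmetric space in
brackets.
\begin{center}
\begin{tabular}{|c|l|}\hline
$\dim F$ & group\\ \hline
3 & $SL_3(\R)$ [5]\\
4 & $SL_4(\R)$ [9], $Sp_4(\R)$ [6]\\
5 & $SL_5(\R)$ [14], $SO(3,2)$ [6]\\
6 & $SL_6(\R)$ [20], $Sp_6(\R)$ [12], $SL_3(\mathbb C)$ [8], $SO(4,2)$ [8],\\
  & $SO(3,3)$ [9], $S^2SL_3(\R)$ [5], $SL_3(\R)\otimes SL_2(\R)$ [7]\\
7 & $SL_7(\R)$ [27], $SO(5,2)$ [10], $SO(4,3)$ [12], $G_2$ [8]\\ \hline
\end{tabular}
\end{center}
By (3), the complexification of $T$ has a zero weight. In the table, only $SO(3,2)$,
$SO(5,2)$, $SO(4,3)$ and $G_2$ have one. In dimension $\le4$, the only irreducible
modules with a zero weight are the trivial module $\R$, the module $\R^{2,1}$, and the
module $\R^3$ of $SO(3)$.

If $\dim F=3$ and $S$ has no other non-compact factor, then $d=4$ by (4). If it has
another one, the complement of $F$ is $\R^2\oplus\R$, $\R^{2,1}$ or $\R^3\oplus\R$,
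since adding a trivial summand to one of the first two gives $d=\dim X_S$. Applying (3)
and (4) in the same way to the other rows leaves six cases.
\begin{description}
\item[Case 1.] $T$ is the sum of $F$ and $m\ge1$ trivial modules. Here $F$ is the
standard module of $SL_k(\R)$, $Sp_{2k}(\R)$, $SL_3(\mathbb C)$ or $SO(4,2)$, and $m=1$
if $\dim F=3$. Or else $T=F\oplus F'\oplus\R$, where $F,F'$ are the standard modules of
two different factors of type $SL_k(\R)$ or $Sp_4(\R)$.
\item[Case 2.] $T=\R^{3,2}$, or $T=\R^{3,2}\oplus\R^2$ with a factor $SL_2(\R)$.
\item[Case 3.] $T=F\oplus\R^{2,1}$, with $F$ the standard module of $SL_3(\R)$,
$SL_4(\R)$ or $Sp_4(\R)$.
\item[Case 4.] $T=\R^4\oplus\R^3$ and $S=SL_4(\R)\times SO(3)$.
\item[Case 5.] $T=\R^{3,3}\oplus\R$.
\item[Case 6.] $T=\R^7$, and $S$ is $SO(5,2)$, $SO(4,3)$ or $G_2$.
\end{description}
In Cases 3--6 the action on $X$ is affine. This is clear if $d=7$. Otherwise
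$T=\R^3\oplus\R^{2,1}$ and $\dim N=1$. Then the linear part of a generator of $N$ is
nilpotent and commutes with the semisimple part of $G$. As $V$ is multiplicity free, it
vanishes, and $N$ consists of translations.

From now on, $\G'$ is a term of the derived series of $\bar\G$ whose Zariski closure $G'$
is perfect. Thus $G'$ is the product of $S$ and a unipotent group.

\section{The conjecture in dimension 7. Dynamical arguments}

\hd{Proposition 4.1.} \emph{Cases 1 and 2 do not occur.}

\pf \emph{Case 1.} By (B), $\G'$ contains an $\R$-regular element $g$ with the following
properties on each non-trivial summand $F$: the eigenvalue $1$ does not occur,
$\dim F^+(g)\ge\dim F^-(g)$, and $F^0(g)=0$ unless $F=\R^{4,2}$. Only the groups $SL_k$
need comment. The interior of the cone in (B) contains a vector fixed by the opposition
involution. On it, the middle weight of each factor with $k$ odd vanishes, and a small
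perturbation makes these weights positive. For generic $\tau$, the element
$h=\tau g\tau^{-1}$ satisfies $F^{\ge}(g)+F^{\ge}(h)=F$.

Suppose that there is one trivial summand and that $F\ne\R^{4,2}$. Take that summand
for $T_j$. Then $t_h=t_g$, and Lemma 2.3 gives a contradiction.

Otherwise $V$ itself is the sum of $F$ and a trivial module, and we form $\G',G'$ from
$\G$ instead of $\bar\G$. There is an invariant flag $V_0\subset V_1\subset V$ with
$V_1/V_0=F$. Being perfect, $G'$ acts trivially on the vector space $V_0$ and on the
affine space $V/V_1$. So it acts on the affine subspace $V_1$. There $t_g\in V_0$, hence
$t_h=t_g$. Now apply Lemma 2.3 with $r=1$.

\emph{Case 2.} Let $T_j=\R^{3,2}$, let $g$ be $\R$-regular, and let $h=\tau g\tau^{-1}$
with $\tau$ generic. The isotropic planes $P=T_j^+(g)$ and $P'=T_j^+(h)$ are
transversal, and $t_g\equiv\nu\bmod P$ for some $\nu\in(P+P')^\perp$. The isometry $w$
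which exchanges dual bases of $P$ and $P'$ and fixes $\nu$ has determinant $1$. So
$w^{-1}\rho_j(\tau)$ stabilizes $P$ and has determinant $1$. It therefore acts
trivially on $P^\perp/P$. Hence $t_h\equiv\nu\bmod P'$, and Lemma 2.3 applies. \eop

\hd{Proposition 4.2.} \emph{Case 3 does not occur.}

\pf Let $E=\R^{2,1}$, and let $\rho$ be the projection to $SO(2,1)$. Call $g\in\G'$
\emph{loxodromic} if $F^0(g)=0$ and $\rho(g)$ is hyperbolic. Let $\nu(g)\in E$ be the
unit fixed vector of $\rho(g)$, oriented as in [M1], so that $\nu(g^{-1})=-\nu(g)$.
Write $t_g=\alpha(g)\nu(g)$. If $\dim F^+(g)=\dim F^+(h)$ and $\alpha(g)\alpha(h)<0$,
then Lemma 2.3 applies to $g$ and a generic conjugate of $h^{-1}$. So \emph{the sign of
$\alpha(g)$ depends only on $\dim F^+(g)$}.

There is a sequence $\g_n\to\infty$ in $\G'$ with $\rho(\g_n)\to1$. Otherwise $\rho$
embeds $\G'$ discretely. Then $\rho(\bar\G)$ is discrete, since it normalizes
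$\rho(\G')$. Also $\rho$ is injective on $\bar\G$, since its kernel is solvable and
normal. This would give $d\le2$.

As a neighbourhood $O$ of $1$ shrinks, the Zariski closure in $S$ of
$\{\g\in\G':\rho(\g)\in O\}$ stabilizes to a normal subgroup. Since $\G'$ is discrete in
$S$, this subgroup contains the factor acting on $F$. The group $\rho(\G')$ is discrete
or dense. Consequently there is $a\in\G'$ such that $\rho(a)$ is trivial or elliptic
and $a$ is generic on $F$. We arrange that its eigenvalues on $F$ are distinct from one
another and from those on $E$. For $SL_k$ we also arrange that no two of them, equal or
not, have product $1$; then $F^0(a)=0$.

The linear part $l(a)$ is semisimple. Put the origin on an axis of $a$, so that
$a^n0=nt$, where $t$ has a non-zero image $\bar t$ in $E$. Let $n\to\infty$ along a
sequence on which $l(a)^n\to1$ on the part with eigenvalues of modulus one. We choose
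$g\in\G'$ with $\rho(g)$ hyperbolic and $(\bar t,\nu(g))\ne0$, such that $g$ and $g^{-1}$
both satisfy:
\begin{enumerate}
\item[(i)] $F^+(a)+g^{-1}F^-(a)+(1-g^{-1})F^0(a)=F$;
\item[(ii)] for large $n$, $a^ng$ is loxodromic, and $\dim F^+(a^ng)$ equals
$\dim F^+(a)$ for $SL_k$ and $2$ for $Sp_4$.
\end{enumerate}
Condition (i) is Zariski open and holds for $g=a$. For $SL_k$ it implies (ii). For
$Sp_4$, take for $g$ a high power of a generic $\R$-regular element; by (Z) the power
can be chosen to keep (i). After passing to a subsequence, $a^ng^{\pm1}$ is then
proximal on $\Lambda^2F$ for large $n$, which gives (ii).

Let $\eta_n$ be the $l(a^ng)$-invariant linear form which induces
$(\nu(a^ng),\cdot)$ on $E$. The $\eta_n$ are bounded. This is clear if $E$ is a
quotient. If $E$ is a subspace and they are unbounded, a normalized limit $\eta$ is a
non-zero form on $F$. The identity $\eta_n\circ l(a)^n=\eta_n\circ l(g)^{-1}$ shows that
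$\eta$ vanishes on the three spaces in (i), which is absurd. Now, with $x=g^{-1}0$,
\[\alpha(a^ng)=\eta_n(a^ngx-x)=n\big((\bar t,\nu(g))+o(1)\big).\]
Replacing $g$ by $g^{-1}$ reverses the sign and preserves $\dim F^+$. This is a
contradiction. \eop

\hd{Proposition 4.3.} \emph{Case 4 does not occur.}

\pf Let $F=\R^4$ and $E=\R^3$, and take $g\in\G'$ with $F^0(g)=0$. The image of $\G'$ in
$SO(3)$ is dense, so the preimage in $\G'$ of a non-empty open set is Zariski dense.
Hence $g$ has conjugates $g_1,\dots,g_m$ such that $F^+(g_i)\oplus F^-(g_j)=F$ for all
$i,j$, and such that $0$ is interior to the convex hull of the vectors
$u_i=t_{g_i}\in E$. So there are $\kappa,K>0$ with the following property: whenever
$|y|\le Kn$, some $j$ satisfies $|y+nu_j|\le(K-\kappa)n$.

Let $C_i$ be the $g_i$-invariant affine subspace parallel to $V^0(g_i)$. Identify it
with $E$ so that $g_iy=R_iy+u_i$, where $R_i$ is a rotation fixing $u_i$. For
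$y\in C_i$, the subspace $y+V^+(g_i)$ meets $C_j+V^-(g_j)$ in one point. Its projection
to $C_j$ is $y$ plus a constant, because $E$ is a subspace or a quotient of $V$.

Fix a large $n$. Call an affine subspace $\Pi$ \emph{admissible} if, for some $i$, its
direction is within $1/n$ of $V^+(g_i)$ and it passes within distance $1$ of a point
$y\in C_i$ with $|y|\le Kn$. Then $\Pi$ meets $C_j+V^-(g_j)$ in a point of norm $O(n)$
whose projection to $C_j$ is $y+O(1)$, with constants independent of $n$. Choose $j$ as
above. Then $g_j^n\Pi$ is admissible, and $g_j^n$ expands $\Pi$ by a factor $\ge2$.

Iterating, we get $\g_k\in\G'$ which expand a fixed $\Pi$ by a factor $\ge2^k$, and such
that $\g_k\Pi$ meets a fixed ball. Summing a geometric series shows that the preimages
of the meeting points are bounded. This contradicts properness. \eop

\section{The case $SO(3,3)$}

Assume Case 5, so that $X=V$. Identify $F=\R^{3,3}$ with $\Lambda^2\R^4$, and
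$\Lambda^4\R^4$ with $\R$. If the trivial factor were a quotient of $V$, then $G'$ would
preserve a hyperplane on which generic elements have fixed points. So it is a subspace,
and every $\tau\in\G'$ acts on $V=F\times\R$ by
\[\tau(x,z)=(Ax+b,\ z+\psi\wedge Ax+c),\qquad A\in SL_4(\R),\ b,\psi\in F,\ c\in\R .\]
Here $A=A_\tau$ is defined up to sign. The first three data of $\tau^{-1}$ are
$A^{-1}$, $-A^{-1}b$, $-A^{-1}\psi$.

The group $G'$ contains the whole Heisenberg group $\{A=1\}$. Otherwise its unipotent
radical is abelian, and hence is $0$ or $F$, since $G'$ is perfect. A generic element
would then be conjugate into $S$ and would fix a point.

The maximal isotropic subspaces of $F$ form two families, $P_u=u\wedge\R^4$ and
$\Lambda^2\ker\chi$. Two such subspaces are complementary if $\chi(u)\ne0$. Say that
$g$ has \emph{positive type} if $F^0(g)=0$ and $F^+(g)$ is of the form $P_u$. If $g,h$
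have positive type and $t_gt_h<0$, then Lemma 2.3 applies to $g$ and a generic
conjugate of $h^{-1}$. So we may assume that $t_g>0$ for all $g\in\G'$ of positive
type.

Fix $g\in\G'$ such that $A_g$ has a unimodular eigenbasis
$\varepsilon_1,\dots,\varepsilon_4$ with eigenvalues $\lambda_1>\dots>\lambda_4>0$ and
$\lambda:=\lambda_1\lambda_4>1$. It has positive type. Choose coordinates in which
$g(x,z)=(A_gx,z+t_g)$. Put $v=\varepsilon_1$, $\varphi=\varepsilon_4^*$ and
$\zeta=v\otimes\varphi\in\mathfrak{sl}_4$. Writing $\tau(\zeta)=A\zeta A^{-1}$, we have
$\tr(\zeta\,\tau(\zeta))=\varphi(Av)\varphi(A^{-1}v)$.

\hd{Lemma 5.1.} \emph{$\varphi(Av)\varphi(A^{-1}v)\ge0$ for every $\tau\in\G'$.}

\pf Let $\delta\in\G'$. The block of $A_\delta$ from $F^+(g)$ to $F^+(g)$ has
determinant $\varepsilon_1^*(A_\delta v)^2$. If this is non-zero, there is a unique
$x\in F^+(g)$ with $\delta(x,0)\in F^-(g)\times\R$. Let $\mu(\delta)$ be the last
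coordinate of $\delta(x,0)$.

Let $L\ge2$ bound $|\varepsilon_1^*(A_\delta v)|^{-1}$ and the coefficients of $\delta$.
The inverse of the block is bounded by a power of $L$. So for $k\ge C\log L$ the
contraction principle shows that $\delta g^k$ has positive type. It also shows that the
fixed point $p\in F$ of $\delta g^k$ satisfies $|A_g^kp-x|\le L^{C}e^{-c k}$, where $c,C$
depend only on $g$. Hence $0<t_{\delta g^k}=kt_g+\mu(\delta)+O(1)$ for $k$ a large
multiple of $\log L$. Thus
\[\mu(\delta)\ge-C'\log L.\tag{5.1}\]

We apply this to $\delta_n=\sigma g^{-n}\tau$, where
$\varepsilon_1^*(A_\sigma\varepsilon_4)\ne0$ and $u=A_\tau v$ satisfies
$\varphi(u)\ne0$. Here $\log L=O(n)$. Reduce $b_\tau,\psi_\tau$ modulo $P_u$ to elements
of $\Lambda^2\ker\varphi$, and let $b_n,\psi_n$ be their images under $A_g^{-n}$. With
$f=\varepsilon_2\wedge\varepsilon_3$ and $\beta(w)=(w\wedge v\wedge u)/\varphi(u)$, we
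have
\[b_n=\lambda^n\beta(b_\tau)f+o(1),\qquad\psi_n=\lambda^n\beta(\psi_\tau)f+o(1).\]
Put $u_n=A_g^{-n}u$. The set $g^{-n}\tau(F^+(g)\times0)$ consists of the points
$(b_n+p,\ c_n+\psi_n\wedge p)$ with $p\in P_{u_n}$, where $c_n=O(n)$.

Write $\sigma^{-1}(F^-(g)\times\R)=(b'+P')\times\R$, and write the last coordinate of
$\sigma(x,z)$ as $z+\psi'\wedge x+c'$. Let $\pi_n$ be the projection onto $P_{u_n}$ along
$P'$. It converges to the projection $\pi$ onto $P_{\varepsilon_4}$ along $P'$. Then
\[\mu(\delta_n)=\psi_n\wedge\pi_n(b'-b_n)+\psi'\wedge\big(b_n+\pi_n(b'-b_n)\big)+O(n).\]
Since $f$, $P_{u_n}$ and $P'$ are isotropic, $f\wedge\pi_nf=0$. Therefore
\[\mu(\delta_n)=\lambda^n\big(\beta(q_1\psi_\tau+q_2b_\tau)+o(1)\big),\qquad
q_1=f\wedge\pi b',\quad q_2=\psi'\wedge(f-\pi f).\]
As $f\notin P_{\varepsilon_4}$, we can fix $\sigma$ with $q_2\ne0$. Put
\[\Xi(\tau)=(q_1\psi_\tau+q_2b_\tau)\wedge v\wedge A_\tau v .\]
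Its zero set is a proper Zariski closed subset of $G'$. By (5.1),
$\Xi(\tau)\varphi(A_\tau v)\ge0$ for all $\tau\in\G'$. Moreover
$\Xi(\tau^{-1})=\Xi(\tau)$, because
$-A^{-1}w\wedge v\wedge A^{-1}v=w\wedge v\wedge Av$. This proves the lemma when
$\Xi(\tau)\ne0$.

For $\theta\in\G'$, the vector $(\lambda_4/\lambda_1)^mg^m\theta(\zeta)$ tends to
$\kappa(\theta)\zeta$, where $\kappa$ is a non-zero regular function. If
$\kappa(\theta_0)$ and $\kappa(\theta)$ are negative, then
$\kappa(\theta_0g^m\theta)>0$ for large $m$. By (Z), it follows that the set
$\{\kappa>0\}$ is Zariski dense. Suppose that the lemma fails for $\tau$. Then it fails
for $\tau g^m\theta$ whenever $\kappa(\theta)>0$ and $m$ is large, so $\Xi$ vanishes at
these elements. By (Z), $\Xi$ vanishes identically, a contradiction. \eop

\hd{Proposition 5.2.} \emph{Case 5 does not occur.}

\pf The group $\G$ acts on $\mathfrak{sl}_4$ through its discrete projection to
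$PSL_4(\R)$. Let $\mathcal K$ be the closed convex cone spanned by $\G'(\zeta)$. By Lemma
5.1, the trace form is non-negative on $\mathcal K\times\mathcal K$. For $\tau\in\G$, the
vector $\tau(\zeta)$ spans the attracting line of $\tau g\tau^{-1}\in\G'$, so it lies in
$\pm\mathcal K$. Thus $\tau(\mathcal K)=\pm\mathcal K$, and the inequality of Lemma 5.1 holds
on a subgroup $\G_0\subset\G$ of index $\le2$.

Let $J$ consist of the matrices $1+Y$ with $Y$ supported in the upper right $2\times2$
block. Then $\dim B/J=5$, while $\asdim\G_0\ge7$. Lemma 2.5 gives $\g_n\in\G_0$ with
matrices $A_n=c_n^{-1}(1+Y_n)c_n'$, where $Y_n\to\infty$. Along a subsequence,
$A_n/|Y_n|\to Y$ and $A_n^{-1}/|Y_n|\to-Y$, with $Y\ne0$ nilpotent. For
$\theta\in\G_0$, the inequality for $\theta^{-1}\g_n\theta$ gives in the limit
$-(\tr(Y\theta(\zeta)))^2\ge0$. The vectors $\theta(\zeta)$ span $\mathfrak{sl}_4$, so
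$Y=0$. This is a contradiction. \eop

\section{The cases $SO(4,3)$ and $G_2$}

In this section $\G$ is as in Theorem B, and $V=\R^{4,3}$ with form $(\cdot,\cdot)$. We
may assume that $l(\G)$ lies in the identity component of $SO(4,3)$.

\hd{6.1. Spinors.} Let $W$ be the split octonions, with norm form
$\langle\cdot,\cdot\rangle$. The space $V$ of imaginary octonions acts on $W$ by left
multiplication, with $v^2=(v,v)$. This identifies $\mathrm{End}\,W$ with
$\R\oplus V\oplus\Lambda^2V\oplus\Lambda^3V$, where a wedge of orthogonal vectors acts as
their product. Vectors and bivectors act as skew operators, and trivectors as symmetric
ones. A decomposable element of positive degree has trace zero and scalar square. For
$\omega\in\mathrm{End}\,W$ we write $\omega[s',s]=\langle s',\omega s\rangle$.

Each $A$ in the identity component of $SO(4,3)$ lifts to $\tilde A\in Spin(4,3)$,
uniquely up to sign. The stabilizer of $1\in W$ is $G_2$. Let $\mathcal C$ be the null cone
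of $W$ in the case of $SO(4,3)$, and the null cone of $1^\perp$ in the case of $G_2$. It
is irreducible.

Fix an $\R$-regular $g_0\in\G$ with positive eigenvalues. They are distinct. Let
$e_1,e_2,e_3,\nu,e_3^*,e_2^*,e_1^*$ be an eigenbasis in decreasing order of the
eigenvalues. The lift of $l(g_0)$ is proximal, with attracting and repelling eigenvectors
$s^\pm\in\mathcal C$. Let $\Lambda$ be the union of the lines in the $\G$-orbit of $\R s^+$.
It is Zariski dense in $\mathcal C$. Thus a product of non-zero polynomials on
$\mathcal C\times\mathcal C$ does not vanish identically on $\Lambda\times\Lambda$.

\hd{Lemma 6.2.} \emph{Let $\omega\ne0$ be decomposable of degree $1$, $2$ or $3$.}
\begin{enumerate}
\item[(1)] \emph{$\omega[s',s]$ does not vanish identically on $\mathcal C\times\mathcal C$. In
degree $3$, $\omega[s,s]$ does not vanish identically on $\mathcal C$.}
\item[(2)] \emph{In degree $1$ or $2$, for generic $\tau\in\G$, the sequence
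$g_0^m\tau\omega$ tends to infinity in the direction $\pm e_1$ or $\pm e_1e_2$
respectively.}
\end{enumerate}

\pf (1) Otherwise $\omega s=cs+\langle z,s\rangle1\pm\langle1,s\rangle z$ for some
$c\in\R$ and $z\in W$. So $c$ is an eigenvalue of multiplicity $\ge6$. As $\omega$ has
trace zero and scalar square, $c=0$ and $\omega^2=0$. Then the image of $\omega$ is
totally isotropic. But it contains the non-null vector $1$.

(2) We need the orbit of $\omega$ to span a module containing $e_1$, respectively
$e_1\wedge e_2$. This follows from irreducibility, except for bivectors and $G_2$. In
that case $\Lambda^2V=\mathfrak g_2\oplus V$ and $e_1\wedge e_2\in\mathfrak g_2$. The
non-zero elements of the summand $V$ have rank $\ge4$, so $\omega$ has a non-zero
component in $\mathfrak g_2$. \eop

\hd{6.3. Margulis's sign.} For $\g:x\mapsto Ax+b$, put
\[\Phi(\g)=\tilde A,\qquad\Psi(\g)=b\tilde A .\]
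The pair is defined up to a common sign, and
$\Psi(\g\theta)=\Psi(\g)\Phi(\theta)+\Phi(\g)\Psi(\theta)$.

Call $\g$ \emph{loxodromic} if $\Phi(\g)$ is proximal, or equivalently if
$\dim V^+(\g)=3$. Its attracting and repelling spinors $s^\pm(\g)$ are annihilated by
$V^\pm(\g)$. Let $\nu(\g)$ be the unit fixed vector of $A$ with
$\nu(\g)s^+(\g)=s^+(\g)$. Then $t_\g=\alpha(\g)\nu(\g)$, where
\[\alpha(\g)=(b,\nu(\g))=\frac{\Psi(\g)[s^-(\g),s^+(\g)]}{\Phi(\g)[s^-(\g),s^+(\g)]}
\tag{6.1}\]
is the Margulis invariant. It is non-zero by properness. Since $\nu(\g)$ is skew,
$\nu(\g^{-1})=-\nu(\g)$ and $\alpha(\g^{-1})=\alpha(\g)$.

Let $g,h$ be loxodromic. After conjugating $h$, we may assume that
$\langle s^+(g),s^+(h^{-1})\rangle\ne0$. Then $V^+(g)$ and $V^+(h^{-1})$ are transversal.
Let $\nu_0$ be the unit vector orthogonal to both with $\nu_0s^+(g)=s^+(g)$. By skewness,
$\nu_0s^+(h^{-1})=-s^+(h^{-1})$. So $t_g\equiv\alpha(g)\nu_0$ and
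$t_{h^{-1}}\equiv-\alpha(h)\nu_0$ modulo these two spaces. By Lemma 2.3,
$\alpha(g)\alpha(h)>0$. Conjugating $\G$ by $-1$ if necessary, we assume that
\emph{$\alpha>0$ on all loxodromic elements}.

\hd{Lemma 6.4.} \emph{Let $\g_n\to\infty$ in $\G$. Then
$\|\Psi(\g_n)\|/\|\Phi(\g_n)\|\to\infty$. If $\Phi(\g_n)/\|\Phi(\g_n)\|\to\Phi$ and
$\Psi(\g_n)/\|\Psi(\g_n)\|\to\Psi$, then}
\[\Phi[s',s]\,\Psi[s',s]\ge0\qquad(s,s'\in\Lambda).\tag{6.2}\]

\pf By the Cartan decomposition, for the first claim we may assume that $A$ is diagonal,
with $Ae_i=a_ie_i$ and $a_i\ge1$. Write $b=\sum b_ie_i+b_0\nu+\sum b_i^*e_i^*$. Use the
basis of $W$ obtained by applying products of the $e_i^*$ to $s^+$. Up to non-zero
constants, the matrix of $\Psi(\g)/\|\Phi(\g)\|$ has among its entries $b_0$, $b_i^*$ and
$b_i/a_i$. So the point $x=-\sum(b_i/a_i)e_i$ satisfies
$|x|+|\g x|\le C\|\Psi(\g)\|/\|\Phi(\g)\|$. Now use properness.

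Let $s,s'\in\Lambda$ with $\Phi[s',s]\ne0$. There are $\theta_m\in\G$ such that
$\Phi(\theta_m)$ tends projectively to the operator $x\mapsto\langle s',x\rangle s$.
Indeed, if $s\in\R\tau s^+$ and $s'\in\R\tau's^+$, take
$\theta_m=\tau g_0^m\tau''g_0^{-m}\tau'^{-1}$ with $\tau''$ generic. For large $m$ the
operator $\Phi\,\Phi(\theta_m)$ is proximal. Let $r_m$ and $\langle r'_m,\cdot\rangle$ be
its top right and left eigenvectors. For large $n$ the element $\g_n\theta_m$ is
loxodromic. By the first claim, the term $\Phi(\g_n)\Psi(\theta_m)$ is negligible in
$\Psi(\g_n\theta_m)$. Letting $n\to\infty$ in (6.1), we get
\[\Psi[r_m',\Phi(\theta_m)r_m]\ \Phi[r_m',\Phi(\theta_m)r_m]\ge0 .\]
As $m\to\infty$, the vectors $r_m'$ and $\Phi(\theta_m)r_m$ tend projectively to $s'$ and
$s$. \eop

\hd{Corollary 6.5.} \emph{$l:\G\to SO(4,3)$ has finite kernel and discrete image.}

\pf Otherwise (6.2) holds with $\Phi$ a non-zero scalar and $\Psi$ a non-zero vector. The
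product in (6.2) is then skew in $(s',s)$, so it vanishes. This contradicts Lemma 6.2.
\eop

\hd{Main Lemma 6.6.} \emph{Suppose that (6.2) holds for $\Phi=t+\Theta$ and
$\Psi=w+\omega\ne0$. Here $t\in\R$, $\Theta\ne0$ is a decomposable bivector, $w\in V$, and
$\omega$ is a decomposable trivector or zero. Then $\omega=0$, and}
\[(e_1e_2)[s',s]\ e_1[s',s]\ \text{ \emph{does not change sign on} }\Lambda\times\Lambda .
\tag{6.3}\]

\pf Suppose that $\omega\ne0$. Choose $\tau$ so that Lemma 6.2(2) holds for $\Theta$ and
$s_0=\tau^{-1}s^-$ satisfies $\omega[s_0,s_0]\ne0$. Near $(s_0,s_0)$ the form $\Psi$ has a
fixed non-zero sign. Apply (6.2) to $(s',s)$ and to $(s,s')$. We obtain
\[|\Theta[s',s]|\le|t|\,|\langle s',s\rangle|\]
whenever the lines through $s,s'\in\Lambda$ are close to $\R s_0$.

Now let $s,s'\in\Lambda$ be any points not orthogonal to $s^+$. Their images under
$\tau^{-1}g_0^{-m}$ tend projectively to $s_0$. So $(g_0^m\tau\Theta)[s',s]$ is bounded,
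and therefore $(e_1e_2)[s',s]=0$. This contradicts Lemma 6.2(1).

Thus $\Psi=w$. Adding (6.2) for $(s',s)$ and for $(s,s')$ gives
$\Theta[s',s]\,w[s',s]\ge0$ on $\Lambda\times\Lambda$. The same then holds for the pair
$g_0^m\tau\Theta$, $g_0^m\tau w$. Take $\tau$ generic and let $m\to\infty$. \eop

\hd{6.7. Proof of Theorem B.} Let $B$ be the Iwasawa subgroup of $SO(4,3)$ defined by our
basis, and identify it with its connected lift to $Spin(4,3)$. Put
$V_1=\{e_1,e_1^*\}^\perp$ and $V_2=\{e_1,e_2,e_2^*,e_1^*\}^\perp$. Let
\[N_1=\{1+e_1x:x\in V_1\},\qquad N_2=\{1+e_2x:x\in V_2\},\qquad J=\exp(e_1\wedge V).\]
The subgroups $N_1\subset J\subset JN_2$ are normal in $B$. The quotient $B_1=B/J$ has
dimension $6$, we have $B/N_1=\R\times B_1$, and $\dim B_1/N_2=3$. An element of $J$ has
the form $j=t+e_1\wedge f$ with $t>0$ and $t^2=1+(e_1,f)^2$. In particular, $e_1j$ is a
positive multiple of $e_1$.

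Suppose that $\asdim\G\ge7$.

\medskip\noindent\emph{Step 1: (6.3) holds.} Lemma 2.5 gives $\g_n\to\infty$ with
$l(\g_n)=c_n^{-1}j_nc_n'$ and $c_n,c_n'\to c$. By Corollary 6.5, $j_n\to\infty$. For
$b\in V$, the product $b(t+e_1\wedge f)$ is a vector plus $b\wedge e_1\wedge f$. So along
a subsequence, the limits in Lemma 6.4 satisfy the hypotheses of the Main Lemma.

\medskip\noindent\emph{Step 2: the image of $\G$ in $B_1$ has $\asdim\le3$.} By (D2), it is
enough to show that the map from this image to $B_1/N_2$ has $\asdim0$. If not, then for
some $R$ the sets $Y$ in (2.1), for the subgroup $JN_2$, contain arbitrarily many
elements whose images in $B_1$ are arbitrarily far apart. As in Lemma 2.5, we get a
sequence of pairs $\g,\g'\in\G$ with
\[l(\g)=qc',\qquad l(\g')=q\,j(1+e_2x)\,c'',\]
where $q\in B$, $j\in J$, $x\to\infty$ in $V_2$, and $c',c''\to c$.

Both $\g$ and $\g'$ preserve $\Lambda$. Apply (6.3) to the spinors $qs'$ and
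$qj(1+e_2x)s$, where $s'\in c'\Lambda$ and $s\in c''\Lambda$. The element $q$ multiplies
$e_1$ and $e_1\wedge e_2$ by positive numbers, and $e_2^2=0$. Hence
\[(e_1e_2)[s',s]\ (e_1+e_1e_2x)[s',s]\]
has the sign occurring in (6.3). Divide by $|x|$ and pass to a limit $\hat x$ of
$x/|x|$. Then $(e_1e_2)[s',s]\,(e_1e_2\hat x)[s',s]$ does not change sign on
$c\Lambda\times c\Lambda$. The first factor is skew and the second is symmetric, so the
product vanishes. This contradicts Lemma 6.2.

Consequently the image of $\G$ in $B/N_1=\R\times B_1$ has $\asdim\le4$.

\medskip\noindent\emph{Step 3: $\asdim f_{N_1}\le2$.} Write $e=e_1$ and fix $R$. By (2.1),
the elements of a set $Y$ with $\operatorname{diam}f_{N_1}(Y)\le R$ have the form
\[\g=p\,m_\g c_\g,\qquad m_\g\in N_1\ltimes V,\quad c_\g\in C_R .\]
For $m\in N_1\ltimes V$ with linear part $1+ex$ and translation part $b$, the functions
$x(m)=x$ and $h(m)=(b,e)$ are homomorphisms. On $\ker h$, the $V_1$-component $y(m)$ of $b$
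is also a homomorphism, and
\[\Phi(m)=1+ex,\qquad\Psi(m)=y+\lambda e+y\wedge e\wedge x\tag{6.4}\]
for some $\lambda\in\R$.

Let $c\in C_R$. By Lemma 6.2 there are finitely many pairs $s_i',s_i\in c\Lambda$ such that
the linear forms $x\mapsto(ex)[s_i',s_i]\,e[s_i',s_i]$ have no common zero in
$V_1\setminus\{0\}$. Let $\ell_c$ be their sum.

\smallskip\noindent\emph{Claim. There are a neighbourhood $O_c$ of $c$ and a constant $K$
such that the following holds for every $L$. Let $\g=(u'c')^{-1}m\,u''c''\in\G$, where
$c',c''\in O_c$, the elements $u',u''$ are translations of length $\le L$, $m\in\ker h$, and
$|\ell_c(x(m))|\le L$. If the word length of $\g$ is large enough in terms of $L$, then
$\|\Psi(m)\|\le K|y(m)|$.}
\smallskip

Suppose not. Then there is a sequence of such elements with $c',c''\to c$ and
$|y|/\|\Psi(m)\|\to0$. By Corollary 6.5 and Lemma 6.4, we can take their word lengths so
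large that also $L/|x|\to0$ and $L|x|/\|\Psi(m)\|\to0$. By (6.4), the limit pair,
conjugated by $c$, is $\Phi=e\hat x$, $\Psi=\lambda e+\omega$. Here $\hat x\ne0$,
$\ell_c(\hat x)=0$, and $\omega$ is a decomposable trivector or zero. The Main Lemma gives
$\omega=0$. So $(e\hat x)[s',s]\,e[s',s]$ does not change sign on
$c\Lambda\times c\Lambda$. Since $\ell_c(\hat x)=0$, all the chosen forms vanish at
$\hat x$. This is absurd, and the Claim follows.

Finitely many sets $O_c$ cover $C_R$. By (D3), we may assume that all $c_\g$, $\g\in Y$,
lie in one of them. The map $\g\mapsto(\ell_c(x(m_\g)),h(m_\g))\in\R^2$ is large scale
uniform, with bounds depending only on $R$. By (D2), it remains to prove the following:
if both coordinates of this map vary by a bounded amount on $Y$, then the $r$-components of
$Y$ have uniformly bounded diameter.

After a left translation, $m_\g=m'_\g u_\g$, with $m'_\g\in\ker h$ and $u_\g$ a bounded
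translation. Let $\Delta x,\Delta y$ be the differences of $x(m'_\g)$ and of $y(m'_\g)$ for
two points of $Y$. If the points are at distance at least some $r_0$, then
\[|\Delta x|\ge1,\qquad|\Delta x\wedge\Delta y|\le K'|\Delta y|,\qquad
|\Delta y|\ge\chi(|\Delta x|)\,|\Delta x|,\tag{6.5}\]
where $\chi$ is continuous and tends to infinity. The first inequality is Corollary 6.5.
The second follows from the Claim and (6.4), and the third from the Claim and Lemma 6.4.

Suppose that the $r$-components can be arbitrarily large. Take maximal $r_0$-separated
subsets of them. These contain arbitrarily long sequences of distinct points, with
consecutive points at distance $\le r+2r_0$. In the limit we obtain an infinite sequence
$(x_i,y_i)\in V_1\times V_1$ with $x_0=y_0=0$ and bounded increments, which satisfies (6.5)
for all $i\ne j$. In particular $x_j\to\infty$.

By (6.5), $x_j-x_i$ is within $K'$ of $\sigma_{ij}(y_j-y_i)$, for real numbers
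$\sigma_{ij}$ which tend to $0$ as $j\to\infty$. So $x_i$ is within $2K'$ of
\[(\sigma_{0j}-\sigma_{ij})y_j+\sigma_{ij}y_i .\]
Let $j\to\infty$ along a subsequence on which the lines $\R y_j$ converge. We find that all
$x_i$ lie within $2K'$ of one line. As they are $1$-separated, two of $x_0,\dots,x_n$ are at
distance $\ge\epsilon n$, for a fixed $\epsilon>0$. For that pair $|\Delta y|=O(n)$. This
contradicts the last inequality in (6.5) and completes Step 3.

By (D2), $\asdim\G\le4+2=6$, contrary to our assumption. By (D1), $\G$ is not
crystallographic. \eop

\hd{6.8. Proof of the Main Theorem.} Suppose that $\G$ is crystallographic and not
virtually solvable. Then one of the six cases of 3.2 occurs. Propositions 4.1, 4.2, 4.3 and
5.2 exclude Cases 1--5. In Case 6 we have $X=V$, and $l(G)$ is the product of $S$ and a
connected group of scalars. The scalars are trivial by Proposition 3.1(3). If $S=SO(5,2)$,
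then $l(\G)$ preserves a form of signature $(5,2)$, and a crystallographic group with this
property is virtually solvable [AMS2]. The groups $SO(4,3)$ and $G_2$ are excluded by
Theorem B. \eop

\section{Higher dimensions. Open questions}

The conjecture remains open for $n\ge8$. We see two obstacles.

In dimension $8$, the eigenvalue $1$ can occur on two composition factors of a non-split
module such as $\R^{4,3}\oplus\R$. Lemma 2.3 does not cover this situation.

The second obstacle seems more serious. For $SO(k+1,k)$, Step 1 of 6.7 needs
$\dim B/J=k(k-1)$ to be smaller than $2k+1$. Among odd $k$, this holds only for $k\le3$. The
first case left is the following.

\hd{Problem.} \emph{Is there a crystallographic subgroup of $\Aff(\R^{11})$ whose linear part
is Zariski dense in $SO(6,5)$?}

\end{document}
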